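# Large deviations and translation invariance for the Gibbs states of $P(\varphi)_2$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine the semiclassical large deviations of the $P(\varphi)_2$ field on the plane, for every polynomial of degree at least four which is bounded below, and uniformly over all Gibbs states. The rate function is the classical action plus a constant for each classical vacuum, and the constants are the exponential weights of the corresponding phases. This extends a theorem of Barashkov and Gubinelli, which needs a convex potential and concerns limits with free boundary conditions. The main step is that, at every value of the coupling, all Gibbs states of $P(\varphi)_2$ are translation invariant. We also prove local bounds uniform in the boundary condition, and chessboard estimates valid for every Gibbs state.

**A.M.S. subject classification:** 60F10, 81T08, 82B26

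This paper concerns the semiclassical limit of two dimensional Euclidean fields in infinite volume when the classical potential is not convex. Barashkov and Gubinelli [4, Theorem 26] proved a Laplace principle, as $\hbar\to0$, for the infinite volume limits of the $\varphi^4_2$ measure with potential $\lambda\varphi^4+m^2\varphi^2/2$ and free boundary conditions. They identify the limit through the uniqueness of solutions of an Euler–Lagrange equation, and for this the potential has to be convex [4, Remark 15]. Here we treat every polynomial potential and every Gibbs state.

Large deviations on the whole plane are also known for the sine-Gordon model at small coupling [3, 16]. On a torus, Gess, Seong and Tsatsoulis [12] obtained a low temperature expansion for the double well $\varphi^4_2$ measure, and Klose and Mayorcas [21] proved a large deviation principle for $\varphi^4_3$. On the plane a non-convex potential can produce several phases [15], and particular low temperature phases have been constructed by cluster expansions [20]. The results we know which describe all states of the model concern the uniqueness regime: weak coupling [2] or, for invariant measures of the $\varphi^4_2$ dynamics, finite susceptibility [5].

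To describe the result, let $P$ be a polynomial of degree $2n\geqslant4$ with positive leading coefficient. Put $U(y)=P(y)+m^2y^2/2$ and $U_*=\min U$, and let $\mathcal V$ be the finite set of *vacua*, the points where $U=U_*$. They may be degenerate. The classical action in an open set $O$ is

$$J_O(\psi)=\int_O\Big(\tfrac12|\nabla\psi|^2+U(\psi)-U_*\Big),\qquad J=J_{\mathbb R^2},$$

with the value $+\infty$ if $\psi\notin H^1_{\rm loc}(O)$. A configuration of finite action approaches one vacuum at infinity. We set $J_v(\psi)=J(\psi)$ if $\psi-v\in L^{2n}(\mathbb R^2)$, and $J_v(\psi)=+\infty$ otherwise. For small $\hbar$, every Gibbs state $\theta$ splits into phases indexed by $v\in\mathcal V$, with weights $w_v(\theta)$. Our main result, Theorem 15, is that for bounded continuous $f$

$$-\hbar\log\int e^{-f/\hbar}\,d\theta=\min_{v\in\mathcal V}\Big\{-\hbar\log w_v(\theta)+\inf_\psi\big(f(\psi)+J_v(\psi)\big)\Big\}+o(1),\tag{1}$$

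uniformly in $\theta$. If there is only one vacuum, every family of Gibbs states has rate function $J$. For a symmetric double well the limits with free boundary conditions have rate function $J$, the two phases have rate functions $J_{\pm v}$, and all intermediate weights occur. So the weights cannot be removed from (1).

The main obstacle is that, with several vacua, the classical equation can have planar kink solutions which minimize the action under all compactly supported perturbations. No argument at the classical level can exclude that a family of Gibbs states concentrates on a kink. We exclude it at each fixed $\hbar$, by proving that *every Gibbs state of $P(\varphi)_2$ is translation invariant* (Theorem 7). On the lattice, statements of this kind are due to Aizenman [1] and Higuchi [19] for the Ising model, and to Coquille, Duminil-Copin, Ioffe and Velenik [7] for the Potts model. We do not know of an earlier version for $P(\varphi)_2$ covering phase coexistence.

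Our proof uses the fact that translations are a continuous symmetry. This is the idea behind the absence of crystalline order in two dimensional particle systems, due to Mermin [23], Fröhlich and Pfister [10] and Richthammer [25]. It does not apply directly to a field, because a translation which is cut off in space changes the short distance singularity of the covariance. We correct its generator by an operator of order zero, which cancels this change.

Section 1 sets up Gibbs states and their couplings with the free field. In Section 2 we use such couplings, in the spirit of [4], to prove a local bound independent of the boundary condition. Bounds of this type for the Langevin dynamics are due to Moinat and Weber [24]. Section 3 proves translation invariance. In Section 4 we transfer the chessboard estimates of Fröhlich and Simon [11] to all Gibbs states. For translation invariant or periodic states of lattice models, such transfers appear in [6, 18]. Section 5 proves (1). We do not compute the weights when the vacua are not related by a symmetry, and we do not address the infinite volume control formula proposed in [4, eq. (5)].

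**Notation.** Let $m>0$, $L=m^2-\Delta$, and

$$\|h\|_O^2=\int_O(|\nabla h|^2+m^2h^2),\qquad \mathcal E_O(h)=\int_O(|\nabla h|^2+h^{2n}).$$

We give $H^1=H^1(\mathbb R^2)$ the norm $\|\cdot\|=\|\cdot\|_{\mathbb R^2}$, with scalar product $(\cdot,\cdot)$. Rectangles are open with sides parallel to the axes, and $\Lambda_r=(-r,r)^2$. We write $\phi_\sigma=\omega_\sigma*\phi$ for a standard even mollification.

On $\mathcal D'(\mathbb R^2)$, let $\mathcal F_O$ be the $\sigma$-algebra generated by $\phi(f)$, $f\in C_c^\infty(O)$, and let $\mathcal F^\Lambda=\mathcal F_{\mathbb R^2\setminus\bar\Lambda}$. A function is *local* if it is $\mathcal F_\Lambda$-measurable for some square $\Lambda$. Tail events are those in $\bigcap_\Lambda\mathcal F^\Lambda$. Relative entropy is denoted by $H(\nu|\mu)$, and by $H_\Lambda(\nu|\mu)$ for the restrictions to $\mathcal F_\Lambda$.

We take $0<\hbar\leqslant1$. Constants may depend on $P$ and $m$, but not on $\hbar$ unless $\hbar$ is said to be fixed. A fixed $\hbar$ can be made equal to $1$ by rescaling the field and changing $P$.

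# 1 Gibbs states and couplings

Let $\gamma=\gamma_\hbar$ be the centred Gaussian measure with covariance $\hbar L^{-1}$, let $[\![\cdot]\!]$ be its Wick ordering, and let $L^{\infty-}=\bigcap_{q<\infty}L^q(\gamma)$. We use the following standard facts [14, 26].

- For bounded, compactly supported $g\geqslant0$, both $V(g)=\int g[\![P(\phi)]\!]$ and $e^{-V(g)/\hbar}$ belong to $L^{\infty-}$. We write $V_\Lambda=V(\mathbb 1_\Lambda)$, $\mathcal Z_\Lambda=\int e^{-V_\Lambda/\hbar}d\gamma$ and $\mu_\Lambda=\mathcal Z_\Lambda^{-1}e^{-V_\Lambda/\hbar}\gamma$.
- The pressure $\mathsf p=\lim|\Lambda|^{-1}\log\mathcal Z_\Lambda$ exists as both sides of the rectangle $\Lambda$ tend to infinity.
- (Hypercontractivity) A variable $Y$ in the $k$-th Wiener chaos satisfies $\gamma(|Y|>t\|Y\|_{L^2})\leqslant C_k\exp(-c_kt^{2/k})$.
- $\gamma$ has the Markov property.

**Definition 1.** *For a square $\Lambda$, let $\mathcal G_\hbar(\Lambda)$ be the set of probability measures $b\,e^{-V_\Lambda/\hbar}\gamma$ with $b\geqslant0$ measurable with respect to $\mathcal F^\Lambda$. Such a measure is regular if its density is in $L^p(\gamma)$ for some $p>1$. A probability measure $\theta$ on $\mathcal D'(\mathbb R^2)$ is a Gibbs state, written $\theta\in\mathcal G_\hbar$, if for every square $\Lambda$ it agrees on $\mathcal F_\Lambda$ with an element of $\mathcal G_\hbar(\Lambda)$.*

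These are the DLR equations of Guerra, Rosen and Simon [17]. We assume no growth or moment condition. Note that $\mathcal G_\hbar(\Lambda')\subseteq\mathcal G_\hbar(\Lambda)$ if $\Lambda\subseteq\Lambda'$, and that $\mathcal G_\hbar$ is convex.

Given a square $\Lambda$, let $\Pi$ be the orthogonal projection of $H^1$ onto $H^1_0(\Lambda)$, and $\Pi^\perp=1-\Pi$. Then

$$\|h\|_\Lambda^2=\|\Pi h\|^2+\|\Pi^\perp h\|^2_\Lambda.\tag{2}$$

Both projections extend to measurable linear maps on a linear space of full $\gamma$-measure containing $H^1$. Under $\gamma$, the field $\Pi\phi$ has the Dirichlet law $\gamma^\Lambda$. It is independent of $\Pi^\perp\phi$, which generates $\mathcal F^\Lambda$ up to null sets.

Let $\gamma'$ be $\gamma$ or $\gamma^\Lambda$, and let $H(\mu|\gamma')<\infty$. There are random variables $\psi\sim\gamma'$ and $K$, with $K$ in the Cameron–Martin space of $\gamma'$, such that

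$$\psi+K\sim\mu,\qquad \mathbb E\|K\|^2\leqslant2\hbar H(\mu|\gamma').\tag{3}$$

This is Talagrand's inequality on Wiener space [9]. One can obtain $K$ from the optimal drift in the Boué–Dupuis formula [22], and the joint law can be chosen measurably in $\mu$. If $\mu^h$ is the shift of $\mu$ by a Cameron–Martin vector $h$, then

$$\hbar H(\mu^h|\gamma')=\hbar H(\mu|\gamma')+\int(\psi,h)\,\mu(d\psi)+\tfrac12\|h\|^2,\qquad \Big|\int(\psi,h)\,\mu(d\psi)\Big|\leqslant\|h\|\sqrt{2\hbar H(\mu|\gamma')}.\tag{4}$$

A *coupling for $\nu$* is a pair $(W,Z)$ with $W\sim\gamma$, $Z\in H^1$ and $W+Z\sim\nu$. The next estimate is a form of the basic one in the variational method, cf. [4, Lemma 21].

**Lemma 2.** *For each rectangle $Q$ with sides in $[1,2]$ there is an $\mathcal F_Q$-measurable $\Xi_Q\geqslant0$, with $\|\Xi_Q\|_{L^q(\gamma)}\leqslant C_q\hbar^{1/2}$ for all $q<\infty$, which has the following property. If $\phi$ and $Z\in H^1$ are random, and the laws of $\phi$ and $\phi+Z$ are absolutely continuous with respect to $\gamma$, then almost surely, for all $\varepsilon>0$,*

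$$\Big|V_Q(\phi+Z)-\int_QP(Z)\Big|\leqslant\varepsilon\,(1+\mathcal E_Q(Z))+C_\varepsilon\,\Xi_Q(\phi).$$

**Proof.** Put $p=2n/(2n-1)$, let $p'$ be the conjugate exponent, and let $0\leqslant j\leqslant2n-1$. Hölder's and Sobolev's inequalities give

$$\|Z^j\|_{L^p(Q)}\leqslant C(1+\mathcal E_Q(Z))^{1/p},\qquad \|Z^j\|_{W^{1,p}(Q)}\leqslant C(1+\mathcal E_Q(Z))^{n}.$$

By extension and interpolation there are $s,\delta>0$ such that $Z^j|_Q$ extends to the plane with $W^{s,p}$ norm at most $C(1+\mathcal E_Q(Z))^{1-\delta}$.

All powers of the kernel of $L^{-1}$ have only logarithmic singularities. Hence, by hypercontractivity, $\mathbb 1_Q[\![\phi_\sigma^k]\!]$ converges in $L^q(\gamma;W^{-s,p'})$, and the limit has norm $O(\hbar^{k/2})$. Passing to the limit in probability in the mollified Taylor expansion, we get

$$V_Q(\phi+Z)=\int_QP(Z)+\sum_{k=1}^{2n}\frac1{k!}\int_Q[\![\phi^k]\!]P^{(k)}(Z).$$

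Young's inequality gives the claim with $\Xi_Q=\big(\sum_k\|\mathbb 1_Q[\![\phi^k]\!]\|_{W^{-s,p'}}\big)^{1/\delta}$. $\square$

Summing over a tiling of a square $\Lambda$ of side at least $1$, we obtain, for any coupling for a measure $\nu\ll\gamma$ with $\mathbb E\|Z\|_\Lambda^2<\infty$,

$$c\,\mathbb E\!\int_\Lambda Z^{2n}-\tfrac14\mathbb E\|Z\|_\Lambda^2-C|\Lambda|\leqslant\mathbb E\,V_\Lambda(W+Z)\leqslant C\big(\mathbb E\,\mathcal E_\Lambda(Z)+|\Lambda|\big).\tag{5}$$

# 2 A priori bounds

Let $R\geqslant3$, let $\nu_0\in\mathcal G_\hbar(\Lambda_R)$ be regular, and let $F\geqslant0$ be bounded and measurable. Consider the probability measure $\nu\propto e^{F/\hbar}\nu_0$. For $\Lambda=\Lambda_\rho$ with $1\leqslant\rho\leqslant R$, the conditional law under $\nu$ of $\Pi\phi$ given $\Pi^\perp\phi=\xi$ is

$$\nu_\xi(d\psi)=\exp\Big(\frac{\Psi(\xi)+F(\xi+\psi)-V_\Lambda(\xi+\psi)}{\hbar}\Big)\gamma^\Lambda(d\psi),\tag{6}$$

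where $\Psi(\xi)$ normalizes. Define

$$\mathfrak h(\rho)=\hbar\,\mathbb E_\nu H(\nu_\xi|\gamma^\Lambda),\qquad \mathfrak e(\rho)=\inf\mathbb E\,\mathcal E_{\Lambda}(Z),$$

with the infimum over couplings for $\nu$. Both are finite, by regularity, (3) and (5). The next lemma is a Caccioppoli inequality for these quantities.

**Lemma 3.** *Let $(W,Z)$ be a coupling for $\nu$, and let $\eta:\mathbb R^2\to[0,1]$ be Lipschitz and equal to $1$ outside $\Lambda=\Lambda_\rho$. Then*

$$\mathfrak h(\rho)+\mathfrak e(\rho)\leqslant C\big(\mathbb E\,\mathcal E_\Lambda(\eta Z)+|\Lambda|+\nu(F)\big).$$

**Proof.** We may assume that $a=\mathbb E\,\mathcal E_\Lambda(\eta Z)+|\Lambda|$ is finite. Put $\xi=\Pi^\perp W+\Pi^\perp Z$. Given $(W,Z)$, draw $(\psi,K)$ as in (3) for the measure $\nu_\xi$. Then $\psi\sim\gamma^\Lambda$ is independent of $(W,Z)$, so

$$\tilde W=\Pi^\perp W+\psi,\qquad\tilde Z=\Pi^\perp Z+K$$

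is another coupling for $\nu$. Since $\Pi^\perp(\eta Z)=\Pi^\perp Z$, (2) and (3) give

$$\mathbb E\|\tilde Z\|_\Lambda^2\leqslant Ca+2\mathfrak h(\rho).\tag{7}$$

Let $h=\Pi(\eta Z)$, so that $\xi+h+\psi=\tilde W+\eta Z$. The Cameron–Martin formula, Jensen's inequality and $F\geqslant0$ give

$$\Psi(\xi)\leqslant\tfrac12\|h\|^2+\int V_\Lambda(\xi+h+\psi)\,\gamma^\Lambda(d\psi).$$

Hence $\mathbb E\Psi(\xi)\leqslant Ca$, by (2) and (5). On the other hand, (6), (5) and (7) give

$$\mathbb E\Psi(\xi)=\mathfrak h(\rho)+\mathbb E\,V_\Lambda(\tilde W+\tilde Z)-\nu(F)\geqslant\tfrac12\mathfrak h(\rho)+c\,\mathbb E\!\int_\Lambda\tilde Z^{2n}-Ca-\nu(F).$$

These two bounds and (7) prove the lemma. $\square$

**Lemma 4.** *For $1\leqslant\rho\leqslant R-1$,*

$$\mathfrak e(R-1)+\mathfrak h(\rho)+\hbar H_{\Lambda_{R-2}}(\nu|\gamma)\leqslant C\big(R^2+\nu(F)\big).$$

**Proof.** Let $R-1\leqslant r<r'\leqslant R$, and take a coupling with $\mathbb E\,\mathcal E_{\Lambda_{r'}}(Z)\leqslant\mathfrak e(r')+1$. Divide $\Lambda_{r'}\setminus\Lambda_r$ into $N$ layers of width $\delta=(r'-r)/N$. One of them, $\Sigma=\Lambda_s\setminus\Lambda_{s-\delta}$, satisfies $\mathbb E\,\mathcal E_\Sigma(Z)\leqslant(\mathfrak e(r')+1)/N$.

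Take $\eta=0$ on $\Lambda_{s-\delta}$, $\eta=1$ outside $\Lambda_s$, and $|\nabla\eta|\leqslant1/\delta$. Since $2n\geqslant4$, we have $2\delta^{-2}Z^2\leqslant Z^{2n}+1+\delta^{-4}$. Therefore

$$\mathcal E_{\Lambda_s}(\eta Z)\leqslant3\mathcal E_\Sigma(Z)+CR^2\delta^{-4}.$$

For $N$ a large enough constant, Lemma 3 now gives

$$\mathfrak e(r)\leqslant\tfrac12\mathfrak e(r')+C\big(R^2(r'-r)^{-4}+\nu(F)\big).$$

Iterate along $r_k=R-(9/10)^k$. Since $\mathfrak e(R)<\infty$ and $(10/9)^4<2$, we obtain the bound on $\mathfrak e(R-1)$. Lemma 3 with $\eta=1$ then bounds $\mathfrak h(\rho)$.

Finally let $\Lambda=\Lambda_{R-1}$, and take a coupling with $\mathbb E\,\mathcal E_\Lambda(Z)\leqslant\mathfrak e(R-1)+1$. Put $\xi=\Pi^\perp(W+Z)$ and $g=\chi\Pi^\perp Z$, where $\chi$ is $1$-Lipschitz, equals $1$ on $\Lambda_{R-2}$ and vanishes outside $\Lambda$. The field $\Pi^\perp W+\psi$ has law $\gamma$ if $\psi\sim\gamma^\Lambda$. Its restriction to $\Lambda_{R-2}$ has the law given by $\nu$ if instead $\psi\sim\nu_\xi^g$. Convexity and monotonicity of the entropy, with (4) and (2), give

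$$\hbar H_{\Lambda_{R-2}}(\nu|\gamma)\leqslant\hbar\,\mathbb E H(\nu_\xi^g|\gamma^\Lambda)\leqslant2\mathfrak h(R-1)+\mathbb E\|g\|^2\leqslant C(R^2+\nu(F)).\qquad\square$$

**Theorem 5.** *There are $C,\kappa>0$, depending only on $P$ and $m$, such that for all $r\geqslant1$, $\nu\in\mathcal G_\hbar(\Lambda_{r+2})$ and $A\in\mathcal F_{\Lambda_r}$,*

$$\nu(A)\leqslant e^{Cr^2/\hbar}\,\gamma_\hbar(A)^\kappa.$$

**Proof.** By truncating $b$ in Definition 1 we may assume that $\nu$ is regular. We may also assume $\gamma(A)>0$. For $t\geqslant0$ let $\nu^t\propto e^{t\mathbb 1_A}\nu$. Lemma 4 with $F=\hbar t\mathbb 1_A$ gives

$$H_{\Lambda_r}(\nu^t|\gamma)\leqslant C_1\big(r^2/\hbar+t\nu^t(A)\big).$$

Choose $\kappa=1/(C_1+1)$ and $t=-\kappa\log\gamma(A)$. By the entropy inequality,

$$\kappa^{-1}t\,\nu^t(A)\leqslant H_{\Lambda_r}(\nu^t|\gamma)+\log\gamma\big(e^{t\mathbb 1_A/\kappa}\big)\leqslant C_1\big(r^2/\hbar+t\nu^t(A)\big)+\log2.$$

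Thus $t\nu^t(A)\leqslant Cr^2/\hbar$. Since $H(\nu^t|\nu)\geqslant0$, we have $\log(e^t\nu(A))\leqslant\log\nu(e^{t\mathbb 1_A})\leqslant t\nu^t(A)$, and the claim follows. $\square$

The theorem applies equally to translated squares, and to every Gibbs state.

**Corollary 6.** *Fix $\hbar$.*

a) *If $\nu\in\mathcal G_\hbar(\Lambda_{r+2})$ and $F$ is $\mathcal F_{\Lambda_r}$-measurable, then $\|F\|_{L^q(\nu)}\leqslant C_{r,q}\|F\|_{L^{2q/\kappa}(\gamma)}$. A Gibbs state agrees on each $\mathcal F_\Lambda$ with a regular element of $\mathcal G_\hbar(\Lambda)$.*

b) *The measures $\mu_\Lambda$ have accumulation points as $\Lambda\nearrow\mathbb R^2$, and all of them are Gibbs states.*

c) *A Gibbs state conditioned on a tail event of positive probability is a Gibbs state.*

**Proof.** The moment bound follows from Theorem 5 and Markov's inequality. Applied to the level sets of the density of $\nu$ on $\mathcal F_{\Lambda_r}$, the theorem also bounds that density in $L^p(\gamma)$ for some $p>1$.

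By the Markov property, the densities on $\mathcal F_\Lambda$ of elements of $\mathcal G_\hbar(\Lambda)$ are exactly the probability densities $be^{-V_\Lambda/\hbar}$ with $b$ measurable, up to null sets, for both $\mathcal F_\Lambda$ and $\mathcal F^\Lambda$. Each of them defines an element of $\mathcal G_\hbar(\Lambda)$, which completes a). They form a convex closed subset of $L^1(\gamma)$, hence a weakly closed one. Weak compactness in $L^p(\gamma)$ and a diagonal argument give b).

The indicator of a tail event is an $L^1(\theta)$ limit of bounded, nonnegative, local, $\mathcal F^\Lambda$-measurable functions. Multiplication by such a function preserves the form in Definition 1, so the same closedness gives c). $\square$

# 3 Translation invariance

**Theorem 7.** *For every $P$, $m$ and $\hbar$, every $\theta\in\mathcal G_\hbar$ is invariant under all translations of $\mathbb R^2$.*

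In this section $\hbar=1$, and $*$ denotes the transpose in $L^2$. Let $\chi\in C_c^\infty(\Lambda_2)$ equal $1$ on $\Lambda_1$, and put $\chi_R=\chi(\cdot/R)$ for $R\geqslant100$. Define

$$\mathsf X=\chi_R\partial_1,\qquad\mathsf T=L\mathsf X+\mathsf X^*L=[L,\mathsf X]-(\partial_1\chi_R)L.$$

The operator $\mathsf T$ is symmetric and of second order. It measures the failure of the localized translation $\mathsf X$ to preserve $\gamma$.

Let $\mathsf K$ be convolution with the Green function of $L$, multiplied by a smooth radial cutoff which equals $1$ near the origin and is supported in the unit disc. Then $\mathsf S=1-L\mathsf K$ is convolution with a $C_c^\infty$ function. Set

$$\mathsf B=-\tfrac12\mathsf K\mathsf T,\qquad\mathsf A=\mathsf X+\mathsf B,\qquad\mathsf N=L\mathsf A+\mathsf A^*L=\tfrac12(\mathsf S\mathsf T+\mathsf T\mathsf S).$$

Thus $\mathsf A$ preserves the Cameron–Martin norm up to the smoothing error $\mathsf N$. The kernels of $\mathsf B$ and $\mathsf N$ are supported within distance $1$ of the diagonal, with both variables in the annulus $\mathbb A_R=\overline{\Lambda_{2R+1}}\setminus\Lambda_{R-1}$. In particular, for test functions $f$,

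$$\mathsf A^*f=-\partial_1f\ \text{ if }\operatorname{supp}f\subset\Lambda_{R-1},\qquad\mathsf A^*f=0\ \text{ if }\operatorname{supp}f\cap\overline{\Lambda_{2R+1}}=\emptyset.\tag{8}$$

**Lemma 8.** *On each $H^s$, the operators $\mathsf B,\mathsf N$ have norm $O(R^{-1})$, and $[\mathsf B,\mathsf X],[\mathsf N,\mathsf X]$ have norm $O(R^{-2})$. From any $H^s$ to any $H^{s'}$, the operator $\mathsf N$ has norm $O(R^{-1})$ and $[\partial_i,\mathsf N]$ has norm $O(R^{-2})$.*

**Proof.** The coefficients of $\mathsf T$ are combinations of derivatives of $\chi_R$ of order at least one. Hence $\mathsf T:H^s\to H^{s-2}$ has norm $O(R^{-1})$. The commutators $[\mathsf T,\mathsf X]$ and $[\partial_i,\mathsf T]$ are again of second order, and their coefficients are $O(R^{-2})$ together with all derivatives. The multiplier $\mathsf K$ has order $-2$, and $\mathsf S$ is smoothing.

If a Fourier multiplier $\mathsf M$ has symbol $a$ with $|\nabla a(k)|\leqslant C\langle k\rangle^{\alpha-1}$, then $[\mathsf M,\chi_R]$ has Fourier kernel proportional to $(a(k)-a(k'))\hat\chi_R(k-k')$. By Young's inequality, for some $M$,

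$$\|[\mathsf M,\chi_R]\|_{H^s\to H^{s-\alpha+1}}\leqslant C\int|k|\langle k\rangle^M|\hat\chi_R(k)|\,dk\leqslant CR^{-1}.\tag{9}$$

Now use $[\mathsf K\mathsf T,\mathsf X]=\mathsf K[\mathsf T,\mathsf X]+[\mathsf K,\chi_R]\partial_1\mathsf T$ and the analogous identities for $\mathsf S\mathsf T$ and $\mathsf T\mathsf S$. $\square$

For a cylinder function $F=\Phi(\phi(f_1),\dots,\phi(f_k))$, with $f_i\in C_c^\infty$ and $\Phi$ smooth with polynomially bounded derivatives, let

$$DF=\sum_i\partial_i\Phi\cdot\phi(\mathsf A^*f_i)$$

be the derivative along the vector field $\phi\mapsto\mathsf A\phi$. Since

$$\mathsf AL^{-1}+L^{-1}\mathsf A^*=L^{-1}\mathsf NL^{-1},\tag{10}$$

Gaussian integration by parts gives

$$\int DF\,d\gamma=\int F\,\Theta\,d\gamma,\qquad\Theta=\tfrac12\int[\![\phi\,\mathsf N\phi]\!].\tag{11}$$

By (11) and the Leibniz rule, $D$ is closable in $L^{\infty-}$. Let $\mathscr D$ be the domain of its closure. On $\mathscr D$ we have (11), the Leibniz rule, and the chain rule for smooth functions with bounded derivatives.

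For $f\in C_c^\infty$ and bounded operators $\mathsf B_i$ on $H^1$, define

$$M(f;\mathsf B_1,\dots,\mathsf B_k)=\int f\,[\![(\mathsf B_1\phi)\cdots(\mathsf B_k\phi)]\!].$$

Precisely, this is the multiple Wiener integral of $(\mathsf B_1^*\otimes\dots\otimes\mathsf B_k^*)\delta_f$, where $\delta_f\in(H^{-1})^{\otimes k}$ is the kernel $h_1\otimes\dots\otimes h_k\mapsto\int fh_1\cdots h_k$. Its squared norm is $\iint f(x)f(y)L^{-1}(x,y)^k$. So for $f$ supported in a disc of radius $2$, we have $\|M\|_{L^2(\gamma)}\leqslant C\|f\|_\infty\prod_i\|\mathsf B_i\|$.

Suppose that the kernels of the $\mathsf B_i$ are supported within distance $2$ of the diagonal, and that $\operatorname{supp}f\subset\Lambda_{3R}$. Split $f$ into $O(R^2)$ pieces by a partition of unity at unit scale. Corollary 6 a) and hypercontractivity give, for every Gibbs state,

$$|\theta(M(f;\mathsf B_1,\dots,\mathsf B_k))|\leqslant CR^2\|f\|_\infty\prod_i\|\mathsf B_i\|_{H^1\to H^1}.\tag{12}$$

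**Lemma 9.** *If $\mathsf B_i\in\{1,\mathsf B,\mathsf N\}$, then $M=M(f;\mathsf B_1,\dots,\mathsf B_k)$ belongs to $\mathscr D$ and*

$$DM=M(\mathsf X^*f;\mathsf B_1,\dots,\mathsf B_k)+\sum_iM(f;\mathsf B_1,\dots,[\mathsf B_i,\mathsf X]+\mathsf B_i\mathsf B,\dots,\mathsf B_k)+\sum_{i<j}M\big(fc_{ij};(\mathsf B_l)_{l\neq i,j}\big),\tag{13}$$

*where $c_{ij}(x)=(\mathsf B_iL^{-1}\mathsf NL^{-1}\mathsf B_j^*)(x,x)$.*

**Proof.** Replace each $\mathsf B_i$ by $\omega_\sigma\mathsf B_i$, where $\omega_\sigma$ acts by convolution. The resulting monomial is a limit of Riemann sums of cylinder polynomials, and belongs to $\mathscr D$. By Wick's theorem, its derivative has two kinds of terms. In the first, one factor $\omega_\sigma\mathsf B_i$ is replaced by $\omega_\sigma\mathsf B_i\mathsf A$ inside the Wick product. In the second, the differentiated factor is contracted with another one.

By (10), the two contractions of the pair $\{i,j\}$ add up to the diagonal of the mollified kernel of $\mathsf B_iL^{-1}\mathsf NL^{-1}\mathsf B_j^*$. That kernel is smooth, so these terms converge to the last sum in (13).

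For the terms of the first kind, write

$$\omega_\sigma\mathsf B_i\mathsf A=\mathsf X\omega_\sigma\mathsf B_i+[\omega_\sigma,\mathsf X]\mathsf B_i+\omega_\sigma([\mathsf B_i,\mathsf X]+\mathsf B_i\mathsf B).$$

Summed over $i$, the first summands give $\mathsf X$ applied to the whole Wick product, and we move it onto $f$. By (9) with $\alpha=0$, the transpose of $[\omega_\sigma,\mathsf X]$ is bounded on $H^{-1}$ uniformly in $\sigma$. It tends to zero on test functions, hence strongly. All the remaining operators converge strongly as well. Therefore the kernels converge in the tensor powers of $H^{-1}$, and the Wiener integrals converge in $L^{\infty-}$. $\square$

**Lemma 10.** *For each $R$ there is a local $Y_R\in L^{\infty-}$, measurable with respect to $\mathcal F^{\Lambda_{R/3}}$, such that every $\theta\in\mathcal G_1$ satisfies*

$$\theta(b'\,DF)=\theta(b'FY_R)\tag{14}$$

*whenever $F\in\mathscr D$, $b'\in L^{\infty-}$ is $\mathcal F^{\Lambda_{3R}}$-measurable, and $F,DF,b'$ are local. Moreover $\theta(Y_R^2)\leqslant C$, uniformly in $R$.*

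**Proof.** Let $g_0\in C_c^\infty(\Lambda_{4R})$ be nonnegative and equal to $1$ on $\Lambda_{3R}$. Put $V=V(g_0)$ and $Y_R=DV+\Theta$. Approximating the exponential by functions with bounded derivatives shows that $e^{-V}\in\mathscr D$, with $De^{-V}=-e^{-V}DV$.

If $b$ is a bounded cylinder function whose test functions are supported outside $\overline{\Lambda_{3R}}$, then $Db=0$ by (8). So (11) applied to $bFe^{-V}$ gives

$$\int b\,DF\,e^{-V}d\gamma=\int b\,FY_R\,e^{-V}d\gamma.$$

This extends to all bounded $\mathcal F^{\Lambda_{3R}}$-measurable $b$. On any large square, $b'\theta$ agrees with $be^{-V}\gamma$ for some $\mathcal F^{\Lambda_{3R}}$-measurable $b$. Truncating this $b$ and using Corollary 6 a) for dominated convergence, we obtain (14).

Next we compute $Y_R$. Let $c(x)=(L^{-1}\mathsf NL^{-1})(x,x)$. For a test function $f$ of either kind in (8), we have $\int(\mathsf A^*f)L^{-1}f=0$. Letting $f$ tend to a point mass and using (10), we see that $c$ is supported in $\mathbb A_R$. Since point masses are bounded in $H^{-2}$, Lemma 8 gives $|c|\leqslant CR^{-1}$ and $|\nabla c|\leqslant CR^{-2}$.

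Let $g=\tilde g(\cdot/R)$, where $\tilde g\in C_c^\infty(\Lambda_3\setminus\overline{\Lambda_{1/2}})$ equals $1$ on $\Lambda_{5/2}\setminus\Lambda_{3/4}$. Write $P(y)=\sum_ka_ky^k$, and let $1^k$ stand for $k$ identity operators. By (13),

$$Y_R=\tfrac12M(g;\mathsf N,1)+\sum_ka_k\Big[M(-\partial_1\chi_R;1^k)+kM(g;\mathsf B,1^{k-1})+\binom k2M(c;1^{k-2})\Big].$$

This shows the stated measurability, and that $Y_R\in\mathscr D$.

Give the operator $1$ the size $1$, and give $\mathsf B$ and $\mathsf N$ the size $R^{-1}$. In each monomial of $Y_R$, the product of $\|f\|_\infty+R\|\nabla f\|_\infty$ and the sizes of the operators is $O(R^{-1})$. Each operation in (13) gains a further factor $R^{-1}$:

- $\|\mathsf X^*f\|_\infty\leqslant CR^{-1}(\|f\|_\infty+R\|\nabla f\|_\infty)$;
- the norm of $[\mathsf B_i,\mathsf X]+\mathsf B_i\mathsf B$ is at most $CR^{-1}$ times the size of $\mathsf B_i$, by Lemma 8;
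- $\|c_{ij}\|_\infty$ is at most $CR^{-1}$ times the sizes of $\mathsf B_i$ and $\mathsf B_j$, by Lemma 8.

Hence (12) gives $|\theta(DY_R)|\leqslant CR^2R^{-2}$. Finally, (14) with $b'=1$ and $F=Y_R$ gives $\theta(Y_R^2)=\theta(DY_R)$. $\square$

**Proof of Theorem 7.** If $R'\geqslant10R$, then (14) with $F=1$ and $b'=Y_{R'}$ gives $\theta(Y_RY_{R'})=0$. So the sequence $(Y_{10^k})_{k\geqslant2}$ is orthogonal and bounded in $L^2(\theta)$, and therefore converges weakly to zero.

Let $F$ be a cylinder function, and put $F_a(\phi)=F(\phi(\cdot+ae_1))$. By (8), $DF_a=\partial_aF_a$ once $R$ is large. Hence

$$\frac d{da}\theta(F_a)=\lim_{k\to\infty}\theta(F_aY_{10^k})=0,$$

where Corollary 6 a) justifies the differentiation. The second coordinate direction is treated in the same way. $\square$

# 4 Chessboard estimates

A general Gibbs state is not known to be reflection positive, so we compare it with $\mu_\Lambda$ in entropy. The comparison is related to the independence of the pressure from boundary conditions [11, 13].

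**Lemma 11.** *Fix $\hbar$. For $\theta\in\mathcal G_\hbar$ and large $R$,*

$$H_{\Lambda_{R-2\sqrt R}}(\theta|\mu_{\Lambda_R})\leqslant CR^{7/4}.$$

**Proof.** Take $\hbar=1$ and $\mu=\mu_{\Lambda_R}$. Let $\nu\in\mathcal G_1(\Lambda_R)$ be regular and agree with $\theta$ on $\mathcal F_{\Lambda_R}$. By Lemma 4 with $F=0$, there are couplings $(W,Z)$ for $\nu$ and $(W,Z')$ for $\mu$, which we glue along $W$, with

$$\mathbb E\big[\mathcal E_{\Lambda_{R-1}}(Z)+\mathcal E_{\Lambda_{R-1}}(Z')\big]\leqslant CR^2.$$

So for some integer $\rho\in[R-\sqrt R,R-2]$, the layer $\Sigma=\Lambda_\rho\setminus\Lambda_{\rho-1}$ has $\mathbb E[\mathcal E_\Sigma(Z)+\mathcal E_\Sigma(Z')]\leqslant CR^{3/2}$.

Let $\Lambda=\Lambda_\rho$. Let $\eta$ be $1$-Lipschitz, equal to $0$ on $\Lambda_{\rho-1}$ and to $1$ outside $\Lambda$. Put

$$\xi=\Pi^\perp(W+Z),\quad\xi'=\Pi^\perp(W+Z'),\quad u=\eta(Z'-Z),\quad h=\Pi u.$$

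Then $\Pi^\perp u=\xi'-\xi$ and $\mathbb E[\mathcal E_\Sigma(u)+\|h\|^2]\leqslant CR^{3/2}$. The measures $\nu$ and $\mu$ have the same conditional kernel (6).

Given $(W,Z,Z')$, draw $\psi\sim\nu_\xi$ and set $\phi=\xi+\psi$, so that $\phi\sim\nu$. The field $\phi+u=\xi'+\psi+h$ equals $\phi$ on $\Lambda_{\rho-1}$. Therefore

$$H_{\Lambda_{\rho-1}}(\nu|\mu)\leqslant\mathbb EH(\nu_\xi^h|\nu_{\xi'}).$$

By (4) and (6), with $\mathbb E_\psi$ the average over $\psi$,

$$H(\nu^h_\xi|\nu_{\xi'})=\Psi(\xi)-\Psi(\xi')+\tfrac12\|h\|^2+\mathbb E_\psi\big[(\psi,h)+V_\Sigma(\phi+u)-V_\Sigma(\phi)\big].$$

Add the same identity with the roles of $\nu$ and $\mu$ exchanged. Its left side is nonnegative, and the terms in $\Psi$ cancel. It remains to bound the expectations of the other terms, and the two cases are symmetric.

By (4) and Lemma 4, $|\mathbb E(\psi,h)|\leqslant(2\mathfrak h(\rho)\mathbb E\|h\|^2)^{1/2}\leqslant CR^{7/4}$. The layer consists of $O(R)$ unit squares $Q$, and $\nu(\Xi_Q)\leqslant C$ by Corollary 6 a). So Lemma 2 gives $\mathbb E[|V_\Sigma(\phi+u)|+|V_\Sigma(\phi)|]\leqslant CR^{3/2}$. $\square$

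Fix an integer $\ell\geqslant1$, and consider the cells $Q_j=\ell j+(0,\ell)^2$, $j\in\mathbb Z^2$. Let $\vartheta_j$ be the composition of reflections in grid lines which maps $Q_0$ to $Q_j$. It acts on functions and on events. For $\mathcal F_{Q_0}$-measurable $F\geqslant0$ put

$$|||F|||=\limsup_\Lambda\Big(\int\prod_{Q_j\subset\Lambda}\vartheta_jF\,d\gamma\Big)^{\ell^2/|\Lambda|},$$

where $\Lambda$ runs over rectangles made of cells, with both sides tending to infinity. The next lemma is the chessboard estimate for the free field [11, 14]. We recall the proof.

**Lemma 12.** *For finite $\Gamma\subset\mathbb Z^2$ and $\mathcal F_{Q_0}$-measurable $F_j\geqslant0$, we have $\int\prod_{j\in\Gamma}\vartheta_jF_j\,d\gamma\leqslant\prod_{j\in\Gamma}|||F_j|||$.*

**Proof.** By monotone convergence we may take the $F_j$ bounded. The traces of the field on vertical lines form a stationary reversible Markov process. A bounded function $G\geqslant0$ of the field in a vertical strip of width $\ell$ therefore defines a positivity preserving transfer operator $\mathcal T_G$ on the $L^2$ space of the trace. Its adjoint corresponds to the mirror image of $G$. For functions $G_1,\dots,G_k$ in consecutive strips,

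$$\int G_1\cdots G_k\,d\gamma=\langle1,\mathcal T_{G_1}\cdots\mathcal T_{G_k}1\rangle\leqslant\prod_i\|\mathcal T_{G_i}\|.$$

For bounded $u$ we have $\langle u,(\mathcal T_G\mathcal T_G^*)^ku\rangle\leqslant\|u\|_\infty^2\langle1,(\mathcal T_G\mathcal T_G^*)^k1\rangle$. By density and the spectral theorem,

$$\|\mathcal T_G\|=\lim_{k\to\infty}\langle1,(\mathcal T_G\mathcal T_G^*)^k1\rangle^{1/2k}.$$

The last scalar product is the integral of $2k$ successive mirror images of $G$. Apply this bound to the columns of $\Gamma$. Then, for each $k$, apply it to the rows of the resulting products. $\square$

For $A\in\mathcal F_{Q_0}$ let $z_\hbar(A)=e^{-\mathsf p\ell^2}|||\mathbb 1_Ae^{-V_{Q_0}/\hbar}|||$. The whole space has $z_\hbar=1$.

**Theorem 13.** *For every $\theta\in\mathcal G_\hbar$, finite $\Gamma\subset\mathbb Z^2$ and events $A_j\in\mathcal F_{Q_0}$,*

$$\theta\Big(\bigcap_{j\in\Gamma}\vartheta_jA_j\Big)\leqslant\prod_{j\in\Gamma}z_\hbar(A_j).$$

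**Proof.** Call the event $A$ and the product $\zeta$. Choose $k$ so that the cells of $\Gamma$ lie in a block of $2k\times2k$ cells. For $R\in\ell\mathbb N$, consider the translates of this block by $2k\ell\mathbb Z^2$ which lie in $\Lambda_{R-2\sqrt R}$. Their number $N$ is of order $R^2$. Let $A^1,\dots,A^N$ be the corresponding translates of $A$.

For $t>0$, expand $\prod_i(1+(e^t-1)\mathbb 1_{A^i})$ and apply Lemma 12 to each term. This gives

$$\mu_{\Lambda_R}\big(e^{t\sum_i\mathbb 1_{A^i}}\big)\leqslant\frac{e^{\mathsf p|\Lambda_R|}}{\mathcal Z_{\Lambda_R}}\big(1+(e^t-1)\zeta\big)^N.$$

By Theorem 7, $\theta(A^i)=\theta(A)$. The entropy inequality, Lemma 11 and the definition of $\mathsf p$ give

$$tN\theta(A)\leqslant o(R^2)+N(e^t-1)\zeta.$$

Let $R\to\infty$ and then $t\to0$. $\square$

By Theorem 7, the estimate also holds for every translate of the grid. A *closed cylinder event* in $Q_0$ is an event $\{(\phi(f_1),\dots,\phi(f_k))\in\mathsf C\}$, with $f_i\in C_c^\infty(Q_0)$ and $\mathsf C\subset\mathbb R^k$ closed.

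**Lemma 14.** *For such an event $A$, we have $\limsup_{\hbar\to0}\hbar\log z_\hbar(A)\leqslant-\inf_AJ_{Q_0}$.*

**Proof.** Let $0\leqslant a<\inf_AJ_{Q_0}$, or $a=0$. The sublevel sets of $J_{Q_0}$ are weakly compact in $H^1(Q_0)$. So there is $\sigma>0$ such that $J_{Q_0}(Z)\geqslant a$ whenever $W+Z\in A$ and $\max_i|W(f_i)|\leqslant\sigma$. The last condition has $\gamma_\hbar$-probability $1-o(1)$.

Let $\Lambda$ be a rectangle of cells, and let $\mathcal Z'_\Lambda$ be the integral of $e^{-V_\Lambda/\hbar}$ over $\bigcap_{Q_j\subset\Lambda}\vartheta_jA$. We may assume that it is positive. Let $\nu$ be the corresponding probability measure, with a coupling as in (3). Then

$$-\hbar\log\mathcal Z'_\Lambda=\hbar H(\nu|\gamma)+\nu(V_\Lambda)\geqslant\mathbb E\big[\tfrac12\|Z\|^2+V_\Lambda(W+Z)\big].$$

Since $\mathcal E_\Lambda\leqslant C(J_\Lambda+|\Lambda|)$, Lemma 2 bounds the right side below by

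$$U_*|\Lambda|+(1-C\varepsilon)\,\mathbb EJ_\Lambda(Z)-(C\varepsilon+C_\varepsilon\hbar^{1/2})|\Lambda|.$$

Applying the first paragraph in each cell gives $\mathbb EJ_\Lambda(Z)\geqslant(1-o(1))a|\Lambda|/\ell^2$, uniformly in $\Lambda$.

Next, shift $\gamma$ by a function which equals a vacuum on $\Lambda$ and is cut off within distance $1$. Jensen's inequality gives $-\hbar\log\mathcal Z_\Lambda\leqslant U_*|\Lambda|+C|\partial\Lambda|$, so $\hbar\mathsf p\geqslant-U_*$. Combine the two bounds, and let $\hbar\to0$ and then $\varepsilon\to0$. $\square$

# 5 Large deviations

Fix $\epsilon>0$, and $\chi\in C_c^\infty(\Lambda_1)$ whose integer translates sum to $1$. Let $E$ be the closure of $C_c^\infty(\mathbb R^2)$ in the weighted Hölder–Besov norm

$$\|\phi\|_{(\epsilon)}=\sup_{x\in\mathbb Z^2}\langle x\rangle^{-\epsilon}\|\chi(\cdot-x)\phi\|_{B^{-\epsilon}_{\infty,\infty}}.$$

It is a separable Banach space, continuously embedded in $\mathcal S'(\mathbb R^2)$, and the balls of $\|\cdot\|_{(\epsilon/2)}$ are compact in it. Theorem 5, Fernique's theorem and a union bound over $x$ give

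$$\theta(\|\phi\|_{(\epsilon/2)}>M)\leqslant e^{(C-cM^2)/\hbar},\qquad\theta\in\mathcal G_\hbar,\ M\geqslant1.\tag{15}$$

So Gibbs states are carried by $E$ and are exponentially tight there. Write $\mathcal W_\theta(f)=-\hbar\log\int e^{-f/\hbar}d\theta$.

**Theorem 15.** *Let $P$ be any polynomial of even degree at least four with positive leading coefficient. There are $\hbar_0>0$ and tail events $(T_v)_{v\in\mathcal V}$ such that, for $\hbar\leqslant\hbar_0$ and $\theta\in\mathcal G_\hbar$, almost surely exactly one of the $T_v$ occurs. With $w_v(\theta)=\theta(T_v)$, every bounded continuous $f:E\to\mathbb R$ satisfies*

$$\lim_{\hbar\to0}\ \sup_{\theta\in\mathcal G_\hbar}\Big|\mathcal W_\theta(f)-\min_{v\in\mathcal V}\Big\{-\hbar\log w_v(\theta)+\inf_E(f+J_v)\Big\}\Big|=0.$$

**Corollary 16.** *Let $\theta^\hbar\in\mathcal G_\hbar$ be any family of Gibbs states.*

a) *It satisfies a large deviation principle in $E$ with speed $1/\hbar$ if and only if the limits $c_v=-\lim\hbar\log w_v(\theta^\hbar)\in[0,\infty]$ exist. The rate function is then $\min_v(c_v+J_v)$.*

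b) *If $U$ has a single global minimizer, the principle always holds, with rate function $J$.*

c) *If $P$ is even and $\mathcal V=\{v,-v\}$, the principle holds with rate function $J$ for all accumulation points of $(\mu_\Lambda)_\Lambda$. Every pair $(c_v,c_{-v})\in[0,\infty]^2$ with minimum $0$ is realized by some family of Gibbs states.*

Part b) with $P(y)=\lambda y^4$ contains Theorem 26 of [4].

We use the following consequence of the Rellich theorem. For a square $Q$,

$$J_Q(\psi_k)\to0\quad\Longrightarrow\quad\min_{v\in\mathcal V}\|\psi_k-v\|_Q\to0.\tag{16}$$

**Lemma 17.** *If $J(\psi)<\infty$, there is a unique $v\in\mathcal V$ with $\psi-v\in L^{2n}$. Moreover there are $h_k\in C_c^\infty$ with $h_k\to\psi-v$ in $E$, $J(v+h_k)\to J(\psi)$ and $J(\psi-h_k)\to0$.*

**Proof.** By (16), on each distant square $x+\Lambda_1$, $x\in\mathbb Z^2$, the function $\psi$ is close to a vacuum. Neighbouring squares overlap and the complement of a box is connected, so this is always the same vacuum $v$. Put $u=\psi-v$. Then $\|u\|_Q\to0$ as the unit square $Q$ goes to infinity.

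Let $2q\leqslant2n$ be the order of vanishing of $U-U_*$ at $v$. Take a distant unit square $Q$, and let $\bar u$ be the mean of $u$ over $Q$. By the inequalities of Poincaré and Chebyshev, $|u-\bar u|\leqslant C\|\nabla u\|_{L^2(Q)}$ on at least half of $Q$. There $u$ is small, so $U(\psi)-U_*\geqslant cu^{2q}$. It follows that $\bar u^{2q}\leqslant CJ_Q(\psi)$, and by Sobolev's inequality

$$\int_Q(u^{2q}+u^{2n})\leqslant C\|u\|_Q^{2q}\leqslant CJ_Q(\psi).$$

Thus the norm $\|\nabla u\|_{L^2}+\|u\|_{L^{2q}}+\|u\|_{L^{2n}}$ is finite. Since $R^{-2}\int_{\Lambda_{2R}}u^2\to0$, cutting off at scale $R$ and mollifying gives $h_k\in C_c^\infty$ converging to $u$ in this norm.

This norm dominates that of $E$. The map $h\mapsto J(v+h)$ is continuous for it, because $U(v+y)-U_*$ contains only powers of $y$ between $2q$ and $2n$. The claims follow. $\square$

**Lemma 18.** *Let $\hbar_k\to0$ and $\theta_k\in\mathcal G_{\hbar_k}$. A subsequence satisfies a large deviation principle in $E$ with a good rate function $I$, and any such $I$ satisfies*

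$$I=\min_{v\in\mathcal V}\big(I(v)+J_v\big).$$

**Proof.** The first assertion follows from (15) and [8, Theorem 3.7]. Write $\hbar=\hbar_k$.

*Step 1: $I\geqslant J$.* Let $Q$ be a square with integer side and let $a<J_Q(\psi)$. The set $\{J_Q\leqslant a\}$ is compact in $\mathcal D'(Q)$. So it is disjoint from some closed cylinder event $A$ in $Q$ which is a neighbourhood of $\psi$. Theorem 13 and Lemma 14 give $\limsup\hbar\log\theta_k(A)\leqslant-a$, and hence $I(\psi)\geqslant a$. Let $Q$ increase to the plane.

*Step 2: if $I(\psi)<\infty$ and $h\in C_c^\infty$, then*

$$I(\psi+h)\leqslant I(\psi)+J(\psi+h)-J(\psi).\tag{17}$$

By Definition 1 and the Cameron–Martin formula, $\theta_k(O+h)=\int_Oe^{-\mathcal A/\hbar}d\theta_k$ for Borel sets $O$, where

$$\mathcal A(\phi)=\phi(Lh)+\tfrac12\|h\|^2+\sum_{j=0}^{2n-1}\int g_j[\![\phi^j]\!],\qquad g_j=\frac{P^{(j)}(h)-P^{(j)}(0)}{j!}\in C_c^\infty.$$

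Let $\mathcal A^\sigma$ be obtained by replacing $[\![\phi^j]\!]$ with $[\![\phi_\sigma^j]\!]$. The $j$-th chaos component of $\mathcal A-\mathcal A^\sigma$ has norm $\hbar^{j/2}o_\sigma(1)$ in $L^2(\gamma_\hbar)$. Fix $t>0$. By hypercontractivity and Theorem 5, for small $\sigma$ and large $k$,

$$\theta_k(|\mathcal A-\mathcal A^\sigma|>t)\leqslant e^{-(I(\psi)+1)/\hbar}.$$

For fixed $\sigma$, the function $\mathcal A^\sigma(\phi)$ is jointly continuous in $(\phi,\hbar)\in E\times[0,1]$. Since $\psi\in H^1_{\rm loc}$ by Step 1, its value at $(\psi,0)$ tends to $d=J(\psi+h)-J(\psi)$ as $\sigma\to0$. So we can fix $\sigma$ such that, for all small balls $O$ centred at $\psi$ and large $k$,

$$\theta_k(O+h)\geqslant e^{-(d+3t)/\hbar}\big(\theta_k(O)-e^{-(I(\psi)+1)/\hbar}\big).$$

Use the large deviation lower bound for $O$ and the upper bound for $\bar O+h$. Shrinking $O$ and letting $t\to0$ gives (17).

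*Step 3.* If $J(\psi)=\infty$, the claim follows from Step 1. Otherwise take $v$ and $h_k$ from Lemma 17. By (17) and lower semicontinuity,

$$I(\psi)\leqslant\liminf_kI(v+h_k)\leqslant I(v)+J(\psi),\qquad I(v)\leqslant\liminf_kI(\psi-h_k)\leqslant I(\psi)-J(\psi),$$

where each chain is trivial if its right side is infinite. Hence $I(\psi)=I(v)+J(\psi)$. $\square$

It remains to identify the numbers $I(v)$. We do this by a Peierls argument, as in [15].

**Lemma 19.** *There are $\hbar_0,\beta>0$, tail events $T_v$, and open neighbourhoods $O_K(v)$ in $E$ of the constants $v\in\mathcal V$, for integers $K\geqslant1$, with the following property. For $\hbar\leqslant\hbar_0$ and $\theta\in\mathcal G_\hbar$, almost surely exactly one $T_v$ occurs, and*

$$\theta(O_K(v)\setminus T_v)\leqslant e^{-\beta K/\hbar}.$$

**Proof.** Let $d$ be the least distance between distinct vacua, with $d=1$ if there is only one. Take $f\in C_c^\infty((0,1)^2)$ with integral $1$, invariant under the symmetries of the square. Call $x\in\mathbb Z^2$ *$v$-good* if $|\phi(f(\cdot-y))-v|<d/2$ for all four $y\in x+\{0,1\}^2$. Call it *bad* if it is $v$-good for no $v$. Adjacent good sites have the same $v$.

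The event that $x$ is bad is a closed cylinder event in $x+(0,2)^2$, invariant under the reflections of this cell. By (16), the action in the cell is bounded away from zero on it. A finite set $\Gamma\subset\mathbb Z^2$ has at least a quarter of its points in one class modulo $2\mathbb Z^2$. So Theorem 13 and Lemma 14, with $\ell=2$, give $\beta>0$ such that for small $\hbar$

$$\theta(\text{all sites of }\Gamma\text{ are bad})\leqslant e^{-2\beta|\Gamma|/\hbar}.$$

A $*$-path is a self-avoiding path which may use diagonal steps. At most $l\,8^l$ $*$-circuits of length $l$ surround the origin. After decreasing $\hbar_0$, the probability that a bad $*$-circuit of length at least $K$ surrounds the origin is at most $e^{-\beta K/\hbar}$. Likewise, almost surely there is no infinite bad $*$-path.

Let $T_v$ be the event that there is an infinite nearest neighbour path of $v$-good sites. It is a tail event. If no $T_v$ occurs, every box is surrounded by a bad $*$-circuit, which has probability zero. Since there is no infinite bad $*$-path, every box is surrounded by a circuit of good sites. This circuit meets every infinite path starting in the box, so at most one $T_v$ occurs.

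Finally, let $O_K(v)$ be the event that all sites with $|x|_\infty\leqslant K$ are $v$-good. On $O_K(v)\setminus T_v$ the good cluster of the origin is finite. It is then surrounded by a bad $*$-circuit of length at least $K$. $\square$

**Proof of Theorem 15.** Consider first a sequence $\theta_k\in\mathcal G_{\hbar_k}$, $\hbar_k\to0$, with $w_v(\theta_k)=1$. Let $I$ be the rate function of a subsequence. For $v'\neq v$, Lemma 19 gives $\theta_k(O_K(v'))\leqslant e^{-\beta K/\hbar_k}$. Hence $I(v')\geqslant\beta K$ for all $K$, that is, $I(v')=\infty$. Since $\inf I=0$, Lemma 18 gives $I=J_v$.

By Varadhan's lemma, $\mathcal W_{\theta_k}(f)\to\inf(f+J_v)$. The sequence was arbitrary, so this convergence is uniform over all Gibbs states with $w_v=1$.

For general $\theta\in\mathcal G_\hbar$, write $\theta=\sum_vw_v(\theta)\theta_v$ with $\theta_v=\theta(\cdot|T_v)$, omitting the terms of weight zero. Each $\theta_v$ is a Gibbs state by Corollary 6 c), and $w_v(\theta_v)=1$. Moreover

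$$\Big|\mathcal W_\theta(f)-\min_v\{-\hbar\log w_v(\theta)+\mathcal W_{\theta_v}(f)\}\Big|\leqslant\hbar\log|\mathcal V|.$$

The theorem follows. $\square$

**Proof of Corollary 16.** We have just seen that states with $w_v=1$ satisfy the principle with rate function $J_v$. If the limits $c_v$ exist, the finite mixtures $\sum_vw_v\theta_v$ therefore satisfy it with rate function $\min_v(c_v+J_v)$. This function takes the value $c_v$ at the constant $v$. So if the principle holds, all subsequential limits of $-\hbar\log w_v$ coincide. This proves a), and b) is a special case.

If $P$ is even, the map $\phi\mapsto-\phi$ exchanges $T_v$ and $T_{-v}$ and preserves each $\mu_\Lambda$. The accumulation points thus have $w_{\pm v}=1/2$, and $\min(J_v,J_{-v})=J$. Conditioning one of them on $T_{\pm v}$ gives Gibbs states in both phases. Their convex combinations realize all weights. $\square$

# Appendix A Overview of the notation

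| | |
|---:|:---|
| $\gamma$, $\gamma^\Lambda$ | free field with covariance $\hbar(m^2-\Delta)^{-1}$, and its Dirichlet version |
| $U$, $\mathcal V$ | classical potential and its global minimizers |
| $J$, $J_v$ | classical action, and its restriction to the vacuum $v$ |
| $\mu_\Lambda$, $\mathsf p$ | measure with free boundary conditions, and the pressure |
| $\mathcal G_\hbar(\Lambda)$, $\mathcal G_\hbar$ | Gibbs measures in $\Lambda$, and on the plane |
| $\mathcal E_O(h)$ | $\int_O(\lvert\nabla h\rvert^2+h^{2n})$ |
| $\mathfrak e$, $\mathfrak h$ | coupling cost and conditional entropy (Section 2) |
| $\mathsf A$, $D$ | corrected localized translation, and the derivative along it (Section 3) |
| $z_\hbar(A)$ | chessboard weight of an event (Section 4) |
| $T_v$, $w_v(\theta)$ | the phase $v$ and its weight (Section 5) |
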